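\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\h}{\mathfrak h}\newcommand{\K}{\mathcal K}\newcommand{\U}{\mathcal U}
\newcommand{\W}{\mathcal W}\newcommand{\e}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{Complete Coassociative ALE Fibrations\\ with Holonomy $G_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every nontrivial finite group $\Gamma\leq SU(2)$ we construct complete manifolds with holonomy $G_2$ that are fibered over $\R^3$ by coassociative ALE spaces of type $\Gamma$. Their tangent cone at infinity is $\R^3\times\C^2/\Gamma$, and their fibers are governed by explicit harmonic Higgs fields. For $\Gamma\neq\Z_2$ there are no singular fibers. For $\Gamma=\Z_2$ the spectral cover ramifies along a parabola, the fibers over the parabola are singular, and the total space is $\R^7$. The main tool is a decay estimate for harmonic three-forms, obtained by comparing them with harmonic functions on the cameral cover.
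\end{abstract}

\tableofcontents

\section{Introduction}

In \cite{li1,cr,sz}, Li, Conlon--Rochon and Sz\'ekelyhidi discovered a complete Calabi--Yau metric on $\C^3$ with tangent cone $\C\times\C^2/\Z_2$ at infinity. Far from the origin, the fibers of $z=z_1^2+z_2^2+z_3^2$ resemble Eguchi--Hanson spaces. Their periods are recorded by the two-valued form $\sqrt z\,dz$, that is, by the spectral curve of a Higgs field on the base.

Is there such a picture for holonomy $G_2$? The adiabatic theory of Donaldson \cite{don} and the duality between M-theory and Type IIA strings \cite{pw} both suggest that there is. Let $\h$ be the real Cartan subalgebra McKay dual to $\Gamma$. A commuting harmonic Higgs field on a three-manifold $Q$ gives an $\h$-valued one-form $\theta$, defined up to the Weyl group, with
\[ d\theta=0,\qquad d^*\theta=0. \]
Kronheimer's construction \cite{kr} turns each value $\theta(x)\in\R^3\otimes\h$ into a hyperk\"ahler ALE space $X_{\theta(x)}$. Barbosa \cite{ba} assembles these spaces into coassociative fibrations with \emph{closed} $G_2$-structures, and asks which of them can be made torsion-free. The torsion-free examples discussed there have a compact flat base, and their holonomy is at most a finite extension of $SU(2)$.

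In this paper we obtain complete fibrations with holonomy equal to $G_2$, for every ADE type. The base is $Q=\R^3$, and the Higgs fields are of two kinds.

\medskip\noindent\textbf{(U) Unramified fields.} Let $\dim\h\geq2$ and
\begin{equation}\label{U}
\theta=d\big(x_1x_2h_2+x_1x_3h_3+x_1k_1+x_2k_2+x_3k_3\big),\qquad h_j,k_j\in\h.
\end{equation}
We ask that the vectors $(\alpha(h_2),\alpha(h_3))$, for $\alpha$ a positive root, be pairwise linearly independent, and that $\alpha(h_2)\alpha(k_3)\neq\alpha(h_3)\alpha(k_2)$ for every root. Both conditions are generic. For $\Gamma=\Z_3$, an example is the spectral cover whose sheets, up to a common shift, are $0$, $d(x_1x_2+x_3)$ and $d(x_1x_3-x_2)$.

\medskip\noindent\textbf{(R) A ramified field.} Let $\Gamma=\Z_2$ and $\h=\R$. On $\widetilde Q=\R^3$, with coordinates $(\tau,u,v)$, put
\begin{equation}\label{R}
\begin{aligned}
x&=\big(\tfrac12(u^2+v^2-\sinh^2\tau),\ u\cosh\tau,\ v\sinh\tau\big),\\
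\theta&=\tau\,dx_1-u\sinh\tau\,dx_2+v\cosh\tau\,dx_3.
\end{aligned}
\end{equation}
This is a double cover branched along the parabola $\K=\{2x_1=x_2^2,\ x_3=0\}$. A $\Z_2$-harmonic function with this branch locus was found by Zhou \cite{zh}, using paraboloidal coordinates. We will verify directly what we need about \eqref{R}.

\medskip
Our main result is the following.

\begin{theorem}\label{main}
Let $\theta$ be of type (U) or (R). For every sufficiently small $\e>0$ there is a manifold $M$ with a complete torsion-free $G_2$-structure $\widetilde\varphi_\e$ such that:
\begin{enumerate}
\item The holonomy is $G_2$, the volume growth is Euclidean, and the tangent cone at infinity is $\R^3\times\C^2/\Gamma$.
\item There is a continuous map $\widetilde\pi:M\to\R^3$ with coassociative fibers. If no root vanishes on $\theta(x)$, the fiber over $x$ is smooth, and after rescaling by $\e^{-1/2}$ it converges to $X_{\theta(x)}$ as $\e\to0$.
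\item In case (U), $\widetilde\pi$ is a smooth fiber bundle and $M\cong\R^3\times\widetilde{\C^2/\Gamma}$.
\item In case (R), $M$ is diffeomorphic to $\R^7$. The fibers over $\K$ are homeomorphic to $\C^2/\Z_2$, and the others are diffeomorphic to $T^*S^2$. Infinitely many of these metrics are pairwise non-homothetic.
\end{enumerate}
\end{theorem}

Let us compare this with earlier work. Joyce--Karigiannis \cite{jk} and Majewski \cite{ma} resolve \emph{compact} orbifolds using nowhere degenerate harmonic data. The complete examples of Euclidean volume growth in \cite{bs,fhn} are asymptotic to cones with smooth links. Karigiannis--Lotay \cite{kl} found coassociative fibrations, with singular fibers, on the examples of \cite{bs}. The closest constructions to ours have holonomy $SU(3)$: they are \cite{li1,cr,sz} and the metrics of Langlais--Majewski \cite{lm} on the resolved conifold. The proposal to insert the metric on $\C^3$ along a branch locus comes from Donaldson's program and Li's work. It is discussed for $\Z_2$-harmonic forms by Yan \cite{yan}, who also conjectures $SO(3)$-symmetric $G_2$ analogues of such Calabi--Yau metrics.

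The proof rests on two ideas. The first is that Kronheimer's quotient supplies a closed three-form together with a closed four-form that is nearly its dual. The leading discrepancy can be removed by a scalar equation on the fibers. The remaining error is not square integrable, so Joyce's existence theorem \cite{joyce} is unavailable. The second idea replaces its $L^2$ estimate by a Morrey estimate. The part of a harmonic three-form that concentrates near the exceptional spheres is described by a harmonic function on the cameral cover. Decay for three-forms in dimension seven therefore follows from decay for functions in dimension three.

Section \ref{higgs} describes the Higgs fields, and section \ref{kron} constructs the fibrations. Section \ref{approx} builds approximate solutions. Section \ref{linear} contains the linear theory, and section \ref{proof} proves Theorem \ref{main}. Section \ref{future} lists questions that we leave open.

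\section{Harmonic Higgs Fields on $\R^3$}\label{higgs}

Constants in $\lesssim$ and $\sim$, as well as large constants $C$ and small constants $c$, are independent of $\e$ and of the point. We write $\theta=\sum\theta_jdx_j$.

\subsection{The Unramified Fields}

For each root, $\alpha(\theta)$ is a nowhere vanishing affine map $\R^3\to\R^3$. The kernel of its linear part is the line
\[ l_\alpha=\{x_1=0,\ \alpha(h_2)x_2+\alpha(h_3)x_3=0\}. \]
Hence $|\alpha(\theta)|\sim1+\dist(x,l_\alpha)$. Different positive roots give different lines. So at every point, all positive roots except at most one satisfy $|\alpha(\theta)|\sim|\theta|$. We put
\[ L=1,\qquad \Lambda=1+\dist\big(x,\textstyle\bigcup l_\alpha\big)\sim\min_\alpha|\alpha(\theta)|. \]

\subsection{The Ramified Field}

Let $d_0=(x_2^2+x_3^2)^{1/2}$, $d_\K=\dist(x,\K)$ and $x_1^\pm=\max(\pm x_1,0)$. In this case we put
\[ L=(1+x_1^+)^{1/2}+\log(2+|x_1|),\qquad \Lambda=L+d_0,\qquad \lambda=\min(d_\K,\Lambda). \]
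These functions are Lipschitz, and $\sup_{B(x,R)}L\lesssim L(x)+R^{1/2}$.

\begin{lemma}\label{parabola}
\begin{enumerate}
\item The map $\widetilde Q\to Q$ is a double cover branched along $\K$, with involution $(\tau,u,v)\mapsto(-\tau,u,-v)$. Both $\theta$ and $\tau$ are odd and harmonic.
\item At the point $(u_0^2/2,u_0,0)$ of $\K$, let $L_0=(1+u_0^2)^{1/2}$. In a suitable isometric complex coordinate $z$ on the normal plane,
\[ \big|\theta\mp\sqrt{2L_0}\,\mathrm{Re}(\sqrt z\,dz)\big|\lesssim L_0^{-1/2}|z|^{3/2}\qquad(|z|\leq cL_0). \]
\item We have $|\theta|^2\sim\lambda\Lambda$, $|d\tau|^{-2}\sim d_\K(d_\K+L)$ and $|\tau|\lesssim\log(2+|x|)$. Where $|\tau|\leq1$, we have $d_0\lesssim L$.
\end{enumerate}
In particular, $|\nabla^k\theta|\lesssim|\theta|\lambda^{-k}$ for each $k$.
\end{lemma}

\begin{proof}
Write $\mathsf s=\sinh\tau$ and $\mathsf c=\cosh\tau$.

(1) If $x_3\neq0$, then $\mathsf s^2$ is the unique positive root of $2x_1+\mathsf s^2=x_2^2/(1+\mathsf s^2)+x_3^2/\mathsf s^2$. In the plane $x_3=0$, the inside of $\K$ is covered by $\tau=0$ and the outside by $v=0$. The vector $n=\partial_\tau x=(-\mathsf{sc},u\mathsf s,v\mathsf c)$ equals $-\partial_ux\times\partial_vx$. So $x$ is a local diffeomorphism off $\tau=v=0$, with $|d\tau|=|n|^{-1}$ and $*d\tau=\pm du\wedge dv$. Thus $\tau$ is harmonic. Differentiating $\theta=(\tau,-x_2\tanh\tau,x_3\coth\tau)$ gives
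\[ \nabla\theta=\mathrm{diag}(0,-\tanh\tau,\coth\tau)-\frac{n\otimes n}{\mathsf{sc}\,|n|^2}, \]
which is symmetric and trace-free.

(2) Put $w=v/L_0+i\tau$. For small $w$, the equation of the normal plane has a solution $u=u_0+O(L_0|w|^2)$. Let $z'$ be the coordinate on this plane whose real and imaginary axes are $(1,-u_0,0)/L_0$ and $(0,0,1)$. Substitution in \eqref{R} gives, uniformly in $u_0$,
\[ z'=\tfrac12L_0w^2+O(L_0|w|^4),\qquad \theta=L_0\,\mathrm{Im}(w\,dz')+O(L_0|w|^3). \]
Take $z=-z'$.

(3) In the tube $d_\K\leq cL$, this computation gives $|\theta|^2\sim|n|^2\sim Ld_\K$. Outside the tube, $\lambda\sim\Lambda$ and $d_\K\sim\Lambda+x_1^-$.

If $|\tau|\leq1$, then $1+u^2+v^2\sim L^2$, $d_0\lesssim L$ and $|\theta|\sim|n|\sim L|\tau|+|v|$. Comparison with the point of $\K$ with $u_0=\pm(u^2+v^2)^{1/2}$ gives $d_\K\lesssim L|\tau|+|v|$. So $|\theta|\sim|n|\sim L$ outside the tube.

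If $|\tau|\geq1$, then $|\theta|\sim|\tau|+d_0$ and $|n|\sim\mathsf s^2+d_0$. The relation $2x_1+\mathsf s^2\sim d_0^2/\mathsf s^2$ now gives $|\theta|\sim\Lambda$, $|n|\sim\Lambda+x_1^-$ and the bound on $\tau$.

The last assertion is the interior estimate for harmonic functions.
\end{proof}

\section{Coassociative ALE Fibrations}\label{kron}

\subsection{Kronheimer's Construction}

Kronheimer \cite{kr} attaches to $\Gamma$ a flat quaternionic vector space $\mathbb V$, with K\"ahler forms $\Omega_j=\langle I_j\cdot,\cdot\rangle$, and a compact group $F$ acting linearly on it. The center of its Lie algebra $\mathfrak f$ is identified with $\h$. Let $\U$ be the quotient by $F$ of the set of $q\in\mathbb V$ where the moment map is central, and let $\zeta:\U\to\R^3\otimes\h$ be the induced map.

The fibers $X_\zeta$ are hyperk\"ahler ALE orbifolds, with $X_0=\R^4/\Gamma$, and $F$ acts freely over their smooth points. The fiber is smooth if no root vanishes on $\zeta$, and its K\"ahler classes are then the $\zeta_j$. It has a single $A_1$ point if exactly one positive root vanishes. For $\Gamma=\Z_2$,
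\[ \mathbb V=\R^4\oplus\R^4,\qquad F=SO(2),\qquad \zeta_j(q_1,q_2)=\langle I_jq_1,q_2\rangle. \]

Let $G$ be the Gram operator of the infinitesimal action $\mathfrak f\to\mathbb V$ at $q$, and let $r^2$ be its least eigenvalue. For $\Z_2$, $r=|q|$. From now on, \emph{a tensor is $O(m)$ if its $k$-th derivative is $\lesssim mr^{-k}$ for each $k$}. It is $o(1)$ if this holds with a constant $m$ that tends to zero with $\e$.

The implicit function theorem, applied to the quadratic moment map, gives three descriptions of $\U$.
\begin{itemize}
\item[(K1)] On the ball of radius $cr$ about $q$, the family is trivial over $|\zeta-\zeta(q)|\leq cr^2$. All derivatives are uniformly bounded after rescaling by $r$.
\item[(K2)] On $|q|^2\geq C|\zeta|$ there is a dilation-equivariant trivialization $(\zeta,y)$, with $y\in\R^4/\Gamma$.
\item[(K3)] An $A_1$ point with root $\alpha$ has stabilizer $U(1)$, and its quaternionic slice is the representation for $\Z_2$. Near it, $\U$ is the product of the $\Z_2$ family with $\R^3\otimes\alpha^\perp$, up to relative errors $O(r|\zeta|^{-1/2})$.
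\end{itemize}
We only use parameters $\zeta=\e\theta(x)$. Put
\[ a=\min_\alpha|\alpha(\zeta)|^{1/2},\qquad A=|\zeta|^{1/2}, \]
normalized so that $a=A$ for $\Z_2$. At most one positive root is small compared with $|\zeta|$. Hence $r\sim a+\dist(\cdot,o)$ on $X_\zeta$, where $o$ is a minimum point of $r$.

\subsection{Closed $G_2$-Structures}

Use the metric of $\mathbb V$ to split $T\U$ into horizontal and vertical parts. Let $\omega_j$ and $\mu=\frac12\omega_j^2$ be the vertical K\"ahler and volume forms. Let $\vartheta$ be the central part of the connection form of the $F$-bundle, and put $\hat\sigma=-d\vartheta$. The vertical part $\sigma$ of $\hat\sigma$ is anti-self-dual \cite{gn}. It vanishes on $X_0$, so it decays like $r^{-4}$. On a smooth fiber, its components represent a basis of $H^2$, and so span the $L^2$ harmonic forms \cite{kr,hhm}.

For $(j,k,l)$ cyclic, define
\[ V_j=\langle G^{-1}d\zeta_k\wedge d\zeta_l\rangle,\qquad \hat\omega_j=\omega_j+V_j,\qquad \hat\mu_0=\mu+\sum_j\big(\omega_j\wedge V_j+\tfrac12V_j^2\big). \]
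For $\Z_2$, the forms $\hat\omega_j$ are used in the Calabi--Yau setting in \cite{lm}. Let $\mathcal I_j$ be the ideal generated by the components of $d\zeta_j$.

\begin{lemma}\label{forms}
We have $d\hat\omega_j=\langle d\zeta_j\wedge\hat\sigma\rangle$ and $d\hat\mu_0\in\mathcal I_1\mathcal I_2\mathcal I_3$.
\end{lemma}

\begin{proof}
Since the moment map is central, the spaces $\mathfrak fq$ and $I_j\mathfrak fq$ are mutually orthogonal. Restricting $\Omega_j$ to their sum and to its complement gives $\Omega_j=\hat\omega_j+\langle\vartheta\wedge d\zeta_j\rangle$. This proves the first formula. Modulo the differential ideal $\mathcal I_j$, the form $\hat\mu_0$ equals $\frac12\hat\omega_j^2$, which is closed modulo $\mathcal I_j$. So $d\hat\mu_0$ lies in $\mathcal I_1\cap\mathcal I_2\cap\mathcal I_3=\mathcal I_1\mathcal I_2\mathcal I_3$.
\end{proof}

Let $\pi:M\to Q$ be the pullback of $\U$ by $\e\theta$. In case (R), we pull back to $\widetilde Q$ and divide by the involution, acting on $\mathbb V$ by $(q_1,q_2)\mapsto(q_1,-q_2)$.

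In case (U), both $d\theta_2$ and $d\theta_3$ are multiples of $dx_1$. So $\hat\mu:=\hat\mu_0$ is closed on $M$. This is the reason for the choice \eqref{U}.

For $\Z_2$, write $d\hat\mu_0=d\zeta_{123}\wedge e$, where $e=O(r^{-4})$ is vertical and closed on fibers. By symmetry and scaling, $e$ is cohomologous to $c_0|\zeta|^{-1}\sigma$ for a constant $c_0$. Integrating from infinity, and using $H^1(\R P^3;\R)=0$, we find a fiberwise primitive $e_1=O(r^{-3})$ of $e-c_0|\zeta|^{-1}\sigma$. We choose it equivariantly under rotations, dilations and the involution. Then
\[ \hat\mu:=\hat\mu_0-\upsilon\wedge\hat\sigma+d\zeta_{123}\wedge e_1,\qquad \upsilon=\frac{c_0}{2|\zeta|}\sum\zeta_j\,d\zeta_k\wedge d\zeta_l, \]
is closed on $\zeta\neq0$.

In both cases, away from the singular fibers, we set
\begin{equation}\label{ansatz}
\varphi=dx_{123}-\sum dx_j\wedge\hat\omega_j,\qquad \psi=\hat\mu-\sum dx_k\wedge dx_l\wedge\hat\omega_j.
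\end{equation}
By Lemma \ref{forms}, $d\theta=0$ gives $d\varphi=0$, and $d^*\theta=0$ gives $d\psi=0$. The form $\varphi$ vanishes on the fibers.

Without the hats, \eqref{ansatz} is a positive three-form and its dual. Let $p$ denote our bound for $|\e\nabla\theta|$, namely $\e$ in case (U) and $a^2/\lambda$ in case (R). Where $p\ll r$, and also $r\lesssim\lambda$ in case (R), the form $\varphi$ is positive and
\begin{equation}\label{error}
E:=\varphi-*\psi=\sum_iv_i\gamma_i+*(\upsilon\wedge\hat\sigma)+O(p^3r^{-3}).
\end{equation}
Here $\gamma_i$ runs through $dx_{123}$ and the forms $dx_j\wedge\omega_k$. Each $v_i$ is a combination of entries of $G^{-1}|_\h$, with coefficients quadratic in $\e\nabla\theta$. In case (U) there is no $\upsilon$ term.

\subsection{Analysis on the Fibers}

Write $D=d+d^*$, and let $\Pi$ be the projection onto $L^2$ harmonic forms. Unlabelled norms are $L^2$ norms.

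\begin{lemma}\label{fiber}
The following hold uniformly on the smooth fibers $X_{\e\theta(x)}$, with derivatives taken along the fiber.
\begin{enumerate}
\item $\|f/r\|\lesssim\|df\|$ for compactly supported functions, and $\|\beta-\Pi\beta\|\lesssim\|rD\beta\|$ for compactly supported forms of even degree.
\item Each entry $v$ of $G^{-1}|_\h$ is the divergence of a gradient field $\Xi=O(r^{-1})$. Its horizontal derivative in $\zeta$ is $O(r^{-3}\log(2+r/a))$.
\item The operator $\mathcal D(f_0,\dots,f_3)=*df_0+d\sum f_j\omega_j$ has a right inverse from three-forms of weight $r^{-2}$ in $C^{1,1/2}$ to functions of weight $r^{-1}$ in $C^{2,1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The fibers are Ricci-flat with asymptotic volume ratio $1/|\Gamma|$. So the Green kernel satisfies $\mathcal G\lesssim\dist^{-2}$ and $|\nabla\mathcal G|\lesssim\dist^{-3}$ \cite{ly}.

(1) The positive function $\mathcal G(r^{-3})\lesssim r^{-1}$ has Laplacian $r^{-3}$, which gives the Hardy inequality. Bochner's formula then gives $\|\gamma/r\|\lesssim\|D\gamma\|$ for forms of odd degree. The second estimate is dual to this one.

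(2) Take $\Xi=-\int\nabla\mathcal G\,v$. It is the unique decaying gradient field with divergence $v$. Under a unit variation of $\zeta$, the metric varies by $O(r^{-2})$ and $v$ by $O(r^{-4})$. So the variation of $\Xi^\flat$ is closed, decays, and has divergence $O(r^{-4})$. Apply $\nabla\mathcal G$ again.

(3) This is a Dirac operator, and $\mathcal D^*\mathcal D$ is the scalar Laplacian on each component. Use $\mathcal G\mathcal D^*$. The error is a decaying harmonic three-form, which vanishes by Bochner's formula and the maximum principle.
\end{proof}

The purpose of $\Xi$ is the following identity. For a parallel form $\gamma$ on the product $\R^3\times X_\zeta$,
\begin{equation}\label{split}
v\gamma=d(\iota_\Xi\gamma)-d^*(\Xi^\flat\wedge\gamma).
\end{equation}

\subsection{The Model at a Branch Point}

Let $\Gamma=\Z_2$. For (K2) we take the explicit chart
\[ q_1=y,\qquad q_2=|y|^{-2}\textstyle\sum\zeta_jI_jy\qquad(|y|^2\geq4|\zeta|). \]
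The involution fixes $y$ and changes the sign of $\zeta$. Let $\varphi_0,\psi_0$ be the flat forms in the coordinates $(x,y)$. Where $r\lesssim\lambda$, we have $\vartheta=O(a^2r^{-3})$ and
\begin{equation}\label{tail}
\varphi=\varphi_0+d\eta,\qquad\psi=\psi_0+d\eta',\qquad \eta,\eta'=O(a^4r^{-3}).
\end{equation}
Indeed, since $\theta$ is harmonic, we may replace $\hat\omega_j$ by $\Omega_j$ in \eqref{ansatz}. The form $\Omega_j$ differs from its flat value by $\frac12d\langle I_jq_2,dq_2\rangle$. Counting both $\zeta$ and $d\zeta$ as first order, $\hat\mu$ differs from its flat value at second order, because $\hat\mu_0$ is even. Radial integration in $\zeta$ supplies its primitive.

Now take $\e=1$ and $\theta_Y=\mathrm{Re}(\sqrt z\,dz)$, with $t=x_1$ and $z=x_2-ix_3$. Then $\zeta_1=0$ and $(\zeta_2+i\zeta_3)^2=z$. Identify $\R^4$ with $\C^2$ using $I_1$. The matrix $Z=q_1q_1^T+q_2q_2^T$ identifies the total space with $\R\times Y$, where
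\[ Y=\mathrm{Sym}^2\C^2\cong\C^3,\qquad z=\det Z,\qquad|q|^4=|Z|^2+2|z|. \]
The functions $(z,y)$ are smooth coordinates near $\{z=0,\ Z\neq0\}$. The forms \eqref{ansatz} become
\[ \varphi=-dt\wedge\omega_{\rm sf}-\mathrm{Re}\,\Omega,\qquad \psi=\tfrac12\omega_{\rm sf}^2-dt\wedge\mathrm{Im}\,\Omega. \]
Here $\omega_{\rm sf}=\frac i2\partial\bar\partial(|z|^2+|q|^2)$, and $\Omega=dz\wedge(\Omega_2+i\Omega_3)$ is a constant holomorphic volume form. On $Y$ we put $r=(|q|^4+1)^{1/4}$ and $s=r+|z|$.

\begin{theorem}[Li \cite{li1}, {\cite[\S2]{li2}}]\label{li}
There is a complete K\"ahler form $\omega_Y=\frac i2\partial\bar\partial\Phi$ such that $(\omega_Y,\Omega)$ is a Calabi--Yau structure. For every $\delta>0$, outside a compact set,
\[ \Phi=\begin{cases}|z|^2+|q|^2+O(s^{\delta-1})&\text{where }r\lesssim|z|,\\ |z|^2+|Z|+O(s^{\delta-1})&\text{where }|z|\lesssim r.\end{cases} \]
\end{theorem}

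We have rescaled Li's metric, and written his regularized leading term separately in the two regions. Replacing $\omega_{\rm sf}$ by $\omega_Y$ gives torsion-free forms $\varphi_Y,\psi_Y$ on $\R\times Y$.

\section{Approximate Solutions}\label{approx}

\subsection{The Morrey Norm}

Put $\ell=\e^{2/3}L^{1/3}$ and $b=a+\ell$. In case (R), we redefine $r=(|q|^4+\ell^4)^{1/4}$ on $M$ and put $s=r+\lambda$. In both cases $r\gtrsim b$ and
\begin{equation}\label{b}
\e^{2/3}\Lambda^{1/3}\lesssim b\lesssim(\e\Lambda)^{1/2}.
\end{equation}
Let $M(x,R)=\{|\pi-x|<R,\ r<R\}$ and $M_R=M(0,R)$.

Fix $\nu=1/10$. Let $K=K(\e)\leq\log(1/\e)$ tend slowly to infinity as $\e\to0$, and put $\delta_0=K^{-\nu/2}$. With $L=L(x)$, define
\[ \W(x,R)=\delta_0\,\e^{4-2\nu}\begin{cases}L^{2-\nu}R^{1+3\nu}&R\leq L,\\ L^{2+3\nu}R^{1-\nu}&L\leq R\leq L^2,\\ R^{2+\nu/2}&R\geq L^2,\end{cases} \]
\[ \|\xi\|_*^2=\sup_{x,\ R\geq\ell(x)}\ \frac1{\W(x,R)}\int_{M(x,R)}\ \sum_{j\leq7}r^{2j}|\nabla^j\xi|^2. \]
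Note that $\W(x,R)\leq\delta_0R^7$ for $R\geq\ell$.

The integral of $\e^4(\Lambda^{\nu/2-1}+L^2\Lambda^{-2})$ over $B(x,R)$ is $\lesssim\W(x,R)$. So a tensor that is $O(m(x,r))$ has bounded norm provided
\begin{equation}\label{density}
\int_{cb}^\infty m^2r^3\,dr\lesssim\e^4\big(\Lambda^{\nu/2-1}+L^2\Lambda^{-2}\big).
\end{equation}
By \eqref{b}, this holds for $m=\e^4r^{-4}$.

\begin{proposition}\label{app}
There are a closed positive three-form $\varphi$, with metric $g$, and a closed four-form $\psi$ on $M$ such that $E=\varphi-*\psi$ is $o(1)$ and
\[ E=\xi_0+\xi_0'+E',\qquad d\xi_0=0,\qquad d^*\xi_0'=0,\qquad\xi_0=O(\e^2r^{-2}), \]
\[ \|E'\|_*+\|\xi_0\otimes\xi_0\|_*+\|\xi_0\otimes E\|_*\lesssim1. \]
\end{proposition}

The proof occupies the next three subsections.

\subsection{The Unramified Case}

Use \eqref{ansatz} on all of $M$. Since $r^2\gtrsim\e\Lambda$, the error $E=O(\e^2r^{-2})$ is $o(1)$. The coefficients of the $v_i$ in \eqref{error} are constant.

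Cover $M$, with bounded overlap, by balls of radius $cr$. By (K1), on each ball the tensors $g$, $v_i$ and $\gamma_i$ agree with their values on a product, up to relative error $O(\e/r)$. Take the field $\Xi$ for $v_i$ on the central fiber, and extend it over the ball independently of $x$. By Lemma \ref{fiber}(2), two such fields differ on an overlap by $O(\e^3r^{-2}\log(2+r\e^{-1/2}))$. Patch them into a field $\Xi_i$ with a partition of unity. Put
\[ \xi_0=d\sum\iota_{\Xi_i}\gamma_i,\qquad\xi_0'=-d^*\sum\Xi_i^\flat\wedge\gamma_i. \]
By \eqref{split}, $E'=O(\e^3r^{-3}\log(2+r\e^{-1/2}))$. The integral in \eqref{density} is $\lesssim\e^5\Lambda^{-1}\log^2(2+\Lambda)$. This proves Proposition \ref{app} in case (U).

\subsection{Gluing along the Parabola}

The second $SU(2)$ acting on $\R^4$ induces an action of $SO(3)$ on $M$. All choices below are made invariantly.

\emph{Topology.} Write $\theta=w_1e+w_2(0,0,1)$, where $e$ is the unit vector in the direction $(1,-u\tau^{-1}\sinh\tau,0)$. Then
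\[ w_1=\mathrm{sgn}(\tau)(\tau^2+u^2\sinh^2\tau)^{1/2},\qquad w_2=v\cosh\tau. \]
The functions $(u,w_1,w_2)$ are global coordinates on $\widetilde Q$. The involution fixes $u$ and $e$, and changes the signs of $w_1$ and $w_2$. Rotating the fibers by the frame determined by $e$ therefore gives a homeomorphism $M\cong\R\times Y=\R^7$. With the smooth structure defined below, $M$ is diffeomorphic to $\R^7$ by \cite{st}.

\emph{Cutting off.} Replace $\lambda$ by a comparable function with $|\nabla^k\lambda|\lesssim\lambda^{1-k}$, still equal to $d_\K$ where $d_\K\leq cL$. Let $\chi_0$ be a cutoff function of $|y|/\lambda$, equal to $1$ for $|y|\leq\lambda$ and to $0$ for $|y|\geq2\lambda$. On $\{s\geq C\ell\}$, replace $\eta,\eta'$ in \eqref{tail} by $\chi_0\eta,\chi_0\eta'$. This makes sense because $(a/\lambda)^4\lesssim(\ell/\lambda)^3+\e^2$. The new forms are flat near the singular fibers, where we use $(x,y)$ as smooth coordinates. By \eqref{error} and \eqref{tail}, $E$ is supported in $r\lesssim\lambda$ and
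\begin{equation}\label{outer}
E=O(a^4\lambda^{-2}r^{-2}).
\end{equation}

\emph{A chart along $\K$.} On $\K$ put $\ell_0=(2\e^2L_0)^{1/3}\sim\ell$, and parametrize $\K$ by $t$ with speed $\ell_0$. Scaling by $\ell_0$ and rotating by the frame of Lemma \ref{parabola}(2) maps part of $\R\times Y$ onto the fibration defined by the leading term of $\e\theta$. Follow this by parallel transport along the segment from that leading term to $\e\theta$. For the transport, use an equivariant connection on $\U$ that is trivial in the chart $(\zeta,y)$.

The resulting map $\Psi$ is a homeomorphism onto a neighborhood of the singular points of the fibers, and a diffeomorphism away from them. We use it to define the smooth structure at those points. By Lemma \ref{parabola}(2), as $\e\to0$, the forms $\ell_0^{-3}\Psi^*\varphi$ and $\ell_0^{-4}\Psi^*\psi$ converge to the cut-off forms $\varphi^c,\psi^c$ of $\theta_Y$. For fixed large $K$, the convergence is smooth and uniform on the shell $\R\times\{K\leq s\leq2K\}$.

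\emph{Gluing.} On this shell there are $t$-invariant forms
\[ \beta,\beta'=O(K^{\nu/4-1}r^{-1})\quad\text{with}\quad\varphi_Y-\varphi^c=d\beta,\quad\psi_Y-\psi^c=d\beta'. \]
To see this, put $\Phi'=\Phi-|z|^2-|q|^2$. Where $\chi_0=1$, take multiples of $dt\wedge d^c\Phi'$ and $d^c\Phi'\wedge(\omega_Y+\omega_{\rm sf})$, and apply Theorem \ref{li}. After scaling by $K$, the rest of the cross-section is uniformly equivalent to a fixed domain $[1,2]\times D^2\times\R P^3$. There both differences are $O(K^{\nu/4-3})$. The real cohomology of this domain relative to $\partial D^2$ lies in degrees $2$ and $5$. So both primitives extend with the stated bound, once a multiple of $dt\wedge d\arg z$ obeying that bound is added to $\beta$.

Write $\varphi_Y=d\eta_Y$ with $\eta_Y$ independent of $t$. The cross-section of the shell is $[1,2]\times S^5$. A homotopy operator on it, applied for each $t$, gives
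\[ \Psi^*\varphi=d\big(\ell_0^3(\eta_Y-\beta+o(1))\big) \]
for fixed $K$. Cut off the last two terms across the shell, and use $d(\ell_0^3\eta_Y)$ inside it. Treat $\psi$ in the same way. Choose $K(\e)$ to grow so slowly that the $o(1)$ terms and the derivatives of $\ell_0$ contribute $O(K^{-10})$.

We now have closed forms on all of $M$, with $E=o(1)$. In the region $\Lambda\lesssim L$ we have $a^4\lambda^{-2}\sim\ell^3/\lambda$. So there $E$ is supported in $s\lesssim L$, and
\begin{equation}\label{inner}
E=O\big(\delta_0^{1/2}(s/\ell)^{\nu/2}\ell^3s^{-1}r^{-2}\big).
\end{equation}

\subsection{Correcting the Error in the Ramified Case}

Let $\chi_1(x)$ vanish for $d_0\leq CL$, equal $1$ for $d_0\geq2CL$, and vary on the scale $\Lambda$.

The part $(1-\chi_1)E$ needs no correction. By \eqref{inner}, its squared norm on $M(x,R)$ is
\[ \lesssim\delta_0\,\ell^{6-3\nu/2}R^{1+3\nu/2}\quad(R\leq L),\qquad\lesssim\delta_0\,\e^{4-\nu}(L+R^{1/2})^{2+\nu}R\quad(R\geq L). \]
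The second bound follows by summing the first along the axis. Both are $\lesssim\W(x,R)$.

On the support of $\chi_1$ we have $\lambda\sim\Lambda$ and $p\sim\e$. Write $v_i=c_i(x)|q|^{-2}$ and $\gamma=\chi_0\chi_1\sum c_i\gamma_i$. The field $\Xi$ for $|q|^{-2}$ is equivariant under rotations and dilations. So on a ball of radius $cr$, the tensors $g$, $\Xi$ and $\e^{-2}\gamma$ agree with product data up to errors of relative order $r/\Lambda$. By \eqref{error} and \eqref{split},
\[ \chi_1E=d(\iota_\Xi\gamma)-d^*(\Xi^\flat\wedge\gamma)+\chi_0\chi_1{*}(\upsilon\wedge\hat\sigma)+E_1, \]
where $E_1=O(\e^2\Lambda^{-1}r^{-1})$ is supported in $r\lesssim\Lambda$. Every term of $\upsilon$ contains $\theta_1=\tau$ or $d\tau$. Lemma \ref{parabola}(3) gives
\[ \upsilon\wedge\hat\sigma=O\big(\e^2\Lambda^{-1}(L+\log\Lambda)\,a^2r^{-4}\big), \]
which satisfies \eqref{density}.

It remains to treat $E_1$. Let $\chi_2=O(1)$ vanish for $r\leq Cb$ and equal $1$ for $r\geq2Cb$. Regard $\chi_2E_1$ as an even form on flat $\R^7$. Convolution with the first derivatives of the Newtonian kernel gives
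\[ \chi_2E_1=d\eta_1+*_0\,d\eta_2,\qquad\eta_1,\eta_2=O\big(\e^2(\Lambda+r)^{-1}\log(2+\Lambda/r)\big) \]
on the support of $\chi_2$. Indeed, the kernel has order $-6$. The ball of radius $c(\Lambda+r)$ contributes the stated bound. A dyadic shell of larger radius $R$ contributes $\lesssim\e^2/R$, since the source is $\lesssim\e^2(d_0+|y|)^{-1}|y|^{-1}$. Derivatives are controlled by interior estimates.

On the support of $\chi_2$, the difference $g-g_0$ is $O(b^2r^{-2})$ and vanishes for $r\geq C\Lambda$. Hence
\[ E_1-d(\chi_2\eta_1)-*d(\chi_2\eta_2)=O\big(\e^2\Lambda^{-1}b^2r^{-3}\log(2+\Lambda/r)\big). \]
For this term, the integral in \eqref{density} is $\lesssim\e^5\Lambda^{-1}\log^2(\Lambda/\e)$. Taking $\xi_0=d(\iota_\Xi\gamma+\chi_2\eta_1)$ completes the proof of Proposition \ref{app}. \qed

\subsection{Local Geometry}

We use one notation for the three situations that occur. The \emph{bubble scale} $\bar b$ is $b$ in case (R). In case (U), it is either $A$, or it is $b$ and we restrict attention to the region $r\ll A$. In the last situation, (K3) lets us replace $\Gamma$ by $\Z_2$ and $\h$ by $\R$.

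\begin{lemma}\label{geom}
\begin{enumerate}
\item The metric $g$ is complete and has bounded geometry at scale $r$. Compactly supported functions satisfy $\|f/r\|\lesssim\|df\|$.
\item Rescale by $\bar b$ at points with $r\lesssim\bar b$, and let $\e\to0$. In case (R) with $b/\ell$ bounded, a subsequence converges to $\R\times Y$. Otherwise a subsequence converges to $\R^3\times X$, where $X$ is ALE. It can be singular only when $\bar b=A$ in case (U), and then has one $A_1$ point.
\item Given $\delta>0$, there is $T_1$ such that, for small $\e$, there is a cutoff $\chi$ equal to $1$ on $r\geq T_1\bar b$, with $|d\chi|\leq\delta/r$. On its support, $g$ is $\delta$-close to the flat metric in the chart $(x,y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The limits and the comparison with the flat metric follow from (K1)--(K3), \eqref{tail} and Theorem \ref{li}. They give bounded geometry. The function $|x|+r$ is proper and Lipschitz, so $g$ is complete.

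In case (U), the Hardy inequality holds fiberwise. In case (R), it holds on $r\geq Cb$ by radial integration in $y$. It extends to $r\leq Cb$ by the Poincar\'e inequality at scale $b$.

For $\chi$, take a slowly varying function of $\log(r/\bar b)$ in case (U), and of $\log\big(r^4/(a^4+\ell^3r)\big)$ in case (R). These logarithms have gradient $\lesssim1/r$ in the transition region.
\end{proof}

\section{Harmonic Forms and Cameral Covers}\label{linear}

The goal of this section is the following substitute for Hodge projection.

\begin{proposition}\label{P}
For small $\e$ there is a linear operator $\mathcal P$ on three-forms such that $d\mathcal PE=0$, $d^*(\mathcal PE-E)=0$ and $\|\mathcal PE\|_*\lesssim\|E\|_*$.
\end{proposition}

\subsection{A Vanishing Theorem}

\begin{lemma}\label{L2}
The manifold $Y$ has no nonzero $L^2$ harmonic forms of degree $2$ or $3$.
\end{lemma}

\begin{proof}
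We begin as in \cite{hit}. An $L^2$ harmonic form $d\eta$ with $\eta/s\in L^2$ vanishes, by integration by parts. If $\xi$ is $L^2$ harmonic of degree $2$, this applies to $\omega_Y\wedge\xi$, because $|d\Phi|\lesssim s$. So $\xi=0$.

The dimension of the space of $L^2$ harmonic forms is a quasi-isometry invariant. In degree $3$ we may therefore average the metric over $U(2)$. The generating vector fields grow at most linearly. By Cartan's formula and the first observation, every $L^2$ harmonic form $\xi$ is then invariant.

Let $X_1,X_2,X_3$ generate $SO(3)$, with $[X_j,X_k]=X_l$. The forms $\xi$ and $*\xi$ are exact and invariant, so they vanish on principal orbits. Put $\beta_l=\iota_{X_j}\iota_{X_k}\xi$, so that $d\beta_l=\iota_{X_l}\xi$. On the principal locus let $\eta=\sum\vartheta^l\wedge\beta_l$, where $\vartheta^l$ is the metric connection form. Then $\iota_{X_l}\eta=\beta_l$, and so $\xi+d\eta$ is basic. The quotient has dimension three and $*\xi$ vanishes on orbits. Hence
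\[ \xi\wedge*\xi=-d\eta\wedge*\xi. \]

The other orbits are the origin and one two-sphere over each $z\neq0$. The integral of $\xi$ over these spheres is a one-form in the variable $\sqrt z$. It is both odd and rotation invariant, so it vanishes. With invariance under the isotropy circle, this shows that the $\beta_l$ vanish along the spheres.

The form $\vartheta^l$ is bounded by the inverse distance to the spheres. Thus $|\eta|\lesssim r\sup|\xi|$, with the supremum over a ball of radius $cr$. So $\eta$ is locally bounded and $\eta/s\in L^2$. The spheres sweep out a set of codimension two, so integration by parts gives $\xi=0$.
\end{proof}

\subsection{The Period Function}

Choose a closed $\h$-valued two-form $\varsigma$, defined away from the singular fibers and supported in $r\leq C\bar b$, such that
\[ \int_{X_{\e\theta(x)}}|\varsigma|^2\lesssim1,\qquad\int_{X_{\e\theta(x)}}\langle k,\sigma\rangle\wedge\varsigma=k\quad(k\in\h). \]
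In case (R), the first condition is only needed where $\lambda\geq\ell$. To construct $\varsigma$, cut off a dilation-invariant primitive of $\hat\sigma$ in the chart (K2), and multiply by the inverse intersection matrix. The $L^2$ bound is uniform because the norm of $\sigma$ is topological. Near an $A_1$ point, pull back the form for $\Z_2$ using (K3).

Every closed three-form on $M$ is exact. For $\xi=d\eta$, define its \emph{period function}
\[ h_\xi(x)=\int_{X_{\e\theta(x)}}\eta\wedge\varsigma. \]
Then $dh_\xi$ is the fiber integral of $\xi\wedge\varsigma$. In case (R), $h_\xi$ is an odd function on $\widetilde Q$. Scaling in the chart $\Psi$ gives $|dh_\xi|\lesssim a^2\sup|\xi|$ near $\K$, so it has locally finite energy.

Call $(x,R)$ \emph{$T$-admissible} if $R\geq T\bar b(x)$. When $\bar b=b$ in case (U), we also require $R\leq A(x)/T$.

\begin{lemma}\label{compare}
There is $C$ with the following property. Given $\delta>0$, let $T$ be large and $\e$ small. Suppose $(x,R)$ is $T$-admissible, and $\xi$ is a closed three-form on $M$ that is coclosed on $M(x,R)$. Put $N=\|\xi\|_{M(x,R)}$, and let $\bar h$ be the harmonic replacement of $h_\xi$ over $B(x,R/4)$. Then
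\[ \|dh_\xi\|_{B(x,R/4)}\leq CN,\qquad\|d(h_\xi-\bar h)\|_{B(x,R/4)}\leq\delta N, \]
\[ \|\xi\|_{M(x,tR)}\leq C\|dh_\xi\|_{B(x,tR)}+(Ct^{7/2}+\delta)N\qquad(t\leq1/4). \]
\end{lemma}

\begin{proof}
It suffices to prove the estimates with $C\delta$ in place of $\delta$. By section \ref{higgs} and \eqref{b}, we have $\bar b\lesssim(\bar b(x)R)^{1/2}\ll R$ throughout $B(x,R)$.

We use the following replacement argument twice. Suppose a model metric on a domain, with operator $D'$, satisfies $\|v/r\|\leq C'\|D'v\|$ for compactly supported forms. Suppose $g$ is $\delta'$-close to it on the support of $\chi$, and $|d\chi|\leq\delta'/r$. Interior estimates give $\|rD'(\chi\xi)\|\lesssim\delta'\|\xi\|$, with the last norm taken on a slightly larger domain. By duality, $\chi\xi$ is within $CC'\delta'\|\xi\|$ of a solution of $D'\xi'=0$.

\emph{Step 1: outside the bubbles.} Take $\chi$ from Lemma \ref{geom}(3), and use the flat model. Hardy's inequality on $\R^4$ gives an absolute constant $C'$. The mean value inequality for $\xi'$ yields
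\begin{equation}\label{bulk}
\|\chi\xi\|_{M(x,tR)}\lesssim(t^{7/2}+\delta)N.
\end{equation}

\emph{Step 2: inside the bubbles.} We claim that there is an $\h$-valued one-form $\beta$ on the base with
\begin{equation}\label{bubble}
\|\xi-\langle\beta\wedge\sigma\rangle\|_{M(x,R/2)\cap\{r\leq T_1\bar b\}}\lesssim\delta N.
\end{equation}
In case (R), we can arrange that $\beta=0$ where $\lambda\leq C\ell$.

Let $\R^k\times X$ be a limit from Lemma \ref{geom}(2), allowing $X=Y$, and let $X'\subset X$ be compact. Compactly supported forms on $X$ satisfy
\[ \|\gamma-\Pi\gamma\|_{X'}\leq\delta\|\gamma\|+C_\delta\|D_X\gamma\|. \]
Otherwise Rellich's theorem would produce a nonzero $L^2$ harmonic form orthogonal to all such forms. On the product, $\|D_X\gamma\|\leq\|D\gamma\|$. Apply this to a solution of $D\xi'=0$, cut off on a box of size $2J$ with $J\gg C_\delta/\delta$. On $B_J\times X'$, the form $\xi'$ is then within $C\delta\|\xi'\|$ of a form that is fiberwise $L^2$ harmonic.

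For smooth $X$, the replacement argument with $\chi=1$ transfers this conclusion to $\xi$. The constant $C'$ is finite on each fixed box. For $X=Y$, the harmonic part vanishes by Lemma \ref{L2}.

Suppose $X$ has an $A_1$ point. First fix $J$. The constant $C'$ is still finite, by Hardy's inequality at the singular point. Then apply the replacement argument to $\chi'\xi$, where $\chi'$ is the cutoff of Lemma \ref{geom}(3) for the small bubble, with parameter $\delta/C'$. The remainder $(1-\chi')\xi$ is covered by the smooth case, with Eguchi--Hanson fibers. So $\xi$ is close to a combination of cut-off $L^2$ harmonic two-forms of $X$ and of the small bubble. With logarithmic cutoffs, these two-forms have $\|rD\,\cdot\|$ small. By Lemma \ref{fiber}(1), they are close to combinations of the components of $\sigma$ on the actual fiber.

The ALE limits form a compact family, and large boxes can be tiled by smaller ones. So one $J$ works for all of them, once $\e$ is small and, in case (R), $b/\ell$ is large. The rest of the bubble region is covered by boxes in $\R\times Y$. Summing over a cover with bounded overlap proves \eqref{bubble}.

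Integrating \eqref{bubble} against $\varsigma$ gives $\|dh_\xi-\beta\|\lesssim\delta N$ on $B(x,R/4)$. Near $\K$, we use the pointwise bound for $dh_\xi$ and interior estimates. With \eqref{bulk}, this proves the first and third inequalities.

\emph{Step 3: harmonicity.} Let $f$ be an $\h$-valued test function on $B(x,R/4)$. In case (R) it is odd, and we cut it off where $\lambda\leq C\ell$. This increases its energy by a bounded factor, by the Poincar\'e inequality for odd functions on circles around $\K$. The form $\xi$ is orthogonal to $d\langle f,\varsigma\rangle$. Since $\sigma$ is anti-self-dual, \eqref{bubble} gives $|\int\langle\beta,df\rangle|\lesssim\delta N\|df\|$. The second inequality follows.
\end{proof}

\subsection{Decay on the Spectral Cover}

For an odd function $f$ in case (R), write $e_f(R)=\int_{B(x,R)}|df|^2$.

\begin{lemma}\label{functions}
There is $C$ such that for each $t\leq1/4$ there is $T$ with the following property. Let $f$ be odd and harmonic over $B(x,R)$, with finite energy.
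\begin{enumerate}
\item If $R\leq L(x)/T$, then $e_f(tR)\leq Ct^2e_f(R)$.
\item If $R\geq TL(x)$, there is $k\in\R$ with
\[ e_{f-k\tau}(tR)\leq Ct^3e_f(R),\quad e_{k\tau}(R)\leq Ce_f(R),\quad e_{k\tau}(tR)\leq Cte_f(R). \]
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $B(x,R/2)$ meets $\K$. Otherwise we use the mean value inequality, with $k=0$.

(1) For a straight branch line, separation of variables gives $|df|^2\lesssim R^{-2}d_\K^{-1}e_f(R)$ on the half ball. For large $T$, the curve $\K$ can be straightened with arbitrarily small distortion. Compare $f$ with its harmonic replacement for the straightened metric.

(2) Take any sequence of examples with $R/L(x)\to\infty$, and rescale to the unit ball. Along a subsequence, the tubes $|\tau|\leq1$ shrink into a line $l$. Outside them we use the sheet $\tau>0$. By Lemma \ref{parabola}(3),
\begin{equation}\label{tau}
e_\tau(3R/4)\sim e_\tau(R)\sim R\log\frac R{L(x)},\qquad e_\tau(tR)\lesssim tR\log\frac R{L(x)}.
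\end{equation}
Away from $l$ the energy of $\tau$ is only $\lesssim R$. So its normalized energy concentrates on $l$.

Choose $k$ so that $f'=f-k\tau$ vanishes at a fixed interior point off $l$. Normalize the rescaled energies so that $e_f+e_{k\tau}=1$. Then $|f'|$ is bounded in $W^{1,2}$, and converges in $L^2$ along a subsequence. Off $l$, the functions $f'$ converge smoothly to a harmonic function. This extends across $l$, which has capacity zero. The identity
\[ \int\chi|df'|^2=\frac12\int|f'|^2\operatorname{div}\nabla\chi \]
shows that the energy measures of $f'$ converge to that of the limit. Hence $\limsup e_{f'}(t)\lesssim t^3$, and the energy of $f'$ does not concentrate on $l$. The concentration of $k\tau$ is therefore shared by $f$. By \eqref{tau}, this gives $\limsup e_{k\tau}/e_f\leq C$. The three estimates follow.
\end{proof}

Combining this with Lemma \ref{compare}, for $\delta=t^2$, gives:

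\begin{corollary}\label{decay}
There is $C$ such that for each $t\leq1/16$, large $T$ and small $\e$, the forms of Lemma \ref{compare} satisfy
\[ \|\xi\|^2_{M(x,tR)}\leq Ct^m\|\xi\|^2_{M(x,R)}. \]
We may take $m=3$ in case (U), or if $B(x,R)$ misses $\K$. In case (R), we may take $m=2$ if $R\leq L(x)/T$, and $m=1$ if $R\geq TL(x)$.
\end{corollary}

\subsection{Construction of the Projection}

\begin{proof}[Proof of Proposition \ref{P}]
Fix $t$ so small that the constants $C$ in the one-step decay estimates satisfy $Ct^{\nu/2}\leq1/4$. Put $R_j=t^{-j}R_0$, with $R_0$ large. Let $P$ be the $L^2$ projection onto the closure of $d\Omega^2_c(M)$.

Split $E=\sum_{j\geq0}E_j$ by a partition of unity, with $E_j$ supported in $M_{2R_{j+1}}$, and vanishing on $M_{R_j}$ for $j\geq1$. Then $PE_j$ is closed, and for $j\geq1$ it is coclosed on $M_{R_j}$.

\emph{Step 1: a slowly growing harmonic form.} In case (R), we construct a closed and coclosed three-form $\kappa$ with
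\begin{equation}\label{kappa}
\|\kappa\|^2_{M_R}\sim R\log R,\qquad\|d(h_\kappa-\tau)\|^2_{B(0,R)}\lesssim\e^{2/3}R^{2/3}\qquad(R\geq R_0).
\end{equation}
Let $\hat\sigma_0$ be the result of cutting off $\hat\sigma$ as $-d(\chi_0\vartheta)$. Cut off the closed forms $d\tau$ and $*d\tau$ on the shell $\lambda\sim C\ell$, keeping them closed. This preserves their size: an odd closed form on the shell has a primitive obtained by integrating around $\K$. Wedging with $\hat\sigma_0$ gives a closed three-form $\kappa_0$ and a closed four-form $\kappa_0'$.

Since $\sigma$ is anti-self-dual, we have $E_\kappa:=\kappa_0+*\kappa_0'=O(|d\tau|a^2\lambda^{-1}r^{-3})$. Its squared norm on a fiber is $\lesssim|d\tau|^2a^2\lambda^{-2}$, supported in $\lambda\gtrsim\ell$. By Lemma \ref{parabola}(3), the integral of this over a plane of constant $x_1$ is $\lesssim\e^{2/3}(1+|x_1|)^{-1/3}$. Hence $\|E_\kappa\|^2_{M_R}\lesssim\e^{2/3}R^{2/3}$.

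By Corollary \ref{decay}, the energy of $P(E_\kappa)_j$ decays inwards with exponent $1-\nu>2/3$. So $\sum P(E_\kappa)_j$ converges and obeys the same bound as $E_\kappa$, as do its scaled derivatives. Subtract it from $\kappa_0$. The result $\kappa$ satisfies \eqref{kappa}, by \eqref{tau}. In case (U), put $\kappa=0$.

\emph{Step 2: regions centered at the origin.} Let $\xi$ be closed on $M$ and coclosed on $M_R$, with $R\geq R_0$. There is $k\in\R$ such that
\[ \|k\kappa\|_{M_R}\lesssim\|\xi\|_{M_R},\qquad\|\xi-k\kappa\|_{M_{tR}}\leq Ct^{3/2}\|\xi\|_{M_R}\leq t^{5/4}\|\xi\|_{M_R}. \]
In case (U), this is Corollary \ref{decay}. In case (R), take $k$ from Lemma \ref{functions}(2) applied to $\bar h$. Then apply Lemma \ref{compare} to $\xi-k\kappa$, using \eqref{kappa}.

Iterate this for $\xi=PE_j$, from $R_j$ down to $R_0$, and let $k_j$ be the sum of the coefficients. The norm $\|\kappa\|_{M_R}$ grows with exponent less than $3/4$. Summing geometric series gives
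\[ \|PE_j-k_j\kappa\|_{M_R}\lesssim\|E_j\|\cdot\begin{cases}(R/R_j)^{5/4}&R_0\leq R\leq R_j,\\(R/R_j)^{3/4}&R\geq R_j.\end{cases} \]
By the estimate at $R_0$, these bounds persist if we adjust $k_j$ to make $PE_j-k_j\kappa$ orthogonal to $\kappa$ on $M_{R_0}$. Then $k_j$ depends linearly on $E$. Define
\[ \mathcal PE=\sum_j(PE_j-k_j\kappa). \]
Since $3/2<2+\nu/2<5/2$, the sum converges locally and $\|\mathcal PE\|^2_{M_R}\lesssim\W(0,R)\|E\|_*^2$.

\emph{Step 3: all other regions.} This is a Campanato iteration. Let $\|E\|_*=1$, fix $x$, and put $N(R)=\|\mathcal PE\|_{M(x,R)}$. Step 2 gives $N(R)^2\lesssim\W(x,R)$ for $R\geq1+|x|$.

Let $\chi$ equal $1$ on $M(x,R)$ and be supported in $M(x,2R)$. Corollary \ref{decay} applies to $\mathcal PE-P(\chi E)$, and gives
\[ N(tR)^2\leq Ct^mN(R)^2+C\,\W(x,R). \]
The exponents of $\W(x,\cdot)$ in its three ranges are $1+3\nu$, $1-\nu$ and $2+\nu/2$. In these ranges we can use $m\geq2$, $m\geq1$ and $m=3$ respectively. For the last one, note that $B(x,R)$ misses $\K$ when $CL(x)^2\leq R\leq c|x|$. In each range, $m$ exceeds the exponent of $\W$ by at least $\nu$.

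The excluded radii form boundedly many intervals of bounded ratio, near $b$, $A$, $L$, $L^2$ and $|x|$. Each of them costs a constant factor. So $N(R)^2\lesssim\W(x,R)$ for all $R\geq\ell(x)$. Interior estimates at scale $r$ bound the derivatives.
\end{proof}

\section{Proof of the Main Theorem}\label{proof}

\subsection{The Torsion-Free Condition}

We use Joyce's form of the equation \cite[\S10.3]{joyce}. Write $\Theta(\varphi)=*_\varphi\varphi$. For small $\xi$,
\[ \Theta(\varphi+\xi)=(1+f_0)*\varphi+f_1\wedge\varphi-*\xi+*\mathcal R(\xi). \]
Here the function $f_0$ and the one-form $f_1$ are defined by $f_0\varphi=\frac73\pi_1\xi$ and $f_1\wedge\varphi=2*\pi_7\xi$. The remainder $\mathcal R$ vanishes to second order. We seek $\xi=\xi_0+\xi_1$ with
\begin{equation}\label{fixed}
\xi_1=\mathcal P\big(E'+f_0E+\mathcal R(\xi)\big).
\end{equation}
Sobolev embedding at scale $r$ gives
\begin{equation}\label{point}
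\sum_{j\leq3}r^j|\nabla^j\xi_1|\lesssim\big(\W(x,r)r^{-7}\big)^{1/2}\|\xi_1\|_*\lesssim\delta_0^{1/2}\|\xi_1\|_*.
\end{equation}
In particular, $\|\xi_1\otimes\xi_1'\|_*\lesssim\delta_0^{1/2}\|\xi_1\|_*\|\xi_1'\|_*$.

By Propositions \ref{app} and \ref{P}, the right side of \eqref{fixed} has bounded norm at $\xi_1=0$. Its Lipschitz constant on any fixed ball tends to zero with $\e$. So there is a solution with $\|\xi_1\|_*\lesssim1$. In case (R), we average $\mathcal P$ to obtain an $SO(3)$-invariant solution.

The form $\widetilde\varphi=\varphi+\xi$ is closed, and smooth by elliptic regularity. Since $\xi=o(1)$, it is positive and its metric is complete. Equation \eqref{fixed} says that $\xi-(1+f_0)E-\mathcal R(\xi)$ is coclosed. As $*\varphi=\psi+*E$, we obtain
\begin{equation}\label{torsion}
d\Theta(\widetilde\varphi)=df_0\wedge\psi+df_1\wedge\varphi.
\end{equation}

\begin{lemma}
For small $\e$, both $f_0$ and $f_1$ vanish. Hence $\widetilde\varphi$ is torsion-free.
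\end{lemma}

\begin{proof}
Since $\widetilde\varphi$ is closed, the left side of \eqref{torsion} has no component of type $7$ with respect to $\widetilde\varphi$ \cite{bryant}. So for a universal constant $c_1\neq0$,
\[ |df_0+c_1\operatorname{curl}f_1|\leq o(1)\big(|df_0|+|df_1|\big). \]
Also $d^*f_1=0$, because $*f_1$ is a constant multiple of the closed form $\xi\wedge\varphi$. Thus $f=(f_0,c_1f_1)$ solves the Dirac equation up to $o(1)|\nabla f|$.

The torsion of $\varphi$ is $o(1)/r$. The Lichnerowicz formula and the Hardy inequality therefore give, for every compactly supported Lipschitz function $\phi$,
\begin{equation}\label{cacc}
\|\nabla(\phi f)\|\leq(1+o(1))\|f\,d\phi\|.
\end{equation}

Put $\rho^2=1+|x|^2+(|q|^4+\ell^4)^{1/2}$. We claim that $\|u\,d\rho/\rho\|\leq\frac12\|du\|$ for compactly supported functions $u$. Take $\chi$ from Lemma \ref{geom}(3), with $\bar b=A$ in case (U). For $\chi u$, use the flat Hardy inequality in dimension seven, whose constant is $2/5$. The errors are at most $C\delta\|du\|$. On the support of $1-\chi$, the ratio $r/\rho$ tends to zero with $\e$, and we use Lemma \ref{geom}(1). This proves the claim.

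Now let $\phi$ be $\rho^{-1}$, cut off at $\rho\sim R$. The claim and \eqref{cacc} give $\|\nabla(\phi f)\|\lesssim R^{-2}\|f\|_{M_{CR}}$. The bounds on $\xi_0$ and $\xi_1$ give $\|f\|^2_{M_{CR}}\lesssim R^3\log R$. Letting $R\to\infty$ and using the Hardy inequality shows that $f=0$.
\end{proof}

\subsection{The Tangent Cone and the Holonomy}

Fix $\e$, and let $R\to\infty$. For each $\delta>0$, the construction and \eqref{point} show that $\widetilde\varphi-\varphi_0\to0$ on $M_R\cap\{r\geq\delta R\}$. Every other point of $M_R$ lies within distance $C\delta R$ of this set.

So the volume growth is Euclidean. Every tangent cone contains the smooth part of $\R^3\times\R^4/\Gamma$ as a dense open set, whose complement is a Lipschitz image of $\R^3$. In a noncollapsed Ricci limit, removing a closed set of codimension greater than one does not change distances \cite[\S3]{cc}. Hence the tangent cone is $\R^3\times\R^4/\Gamma$.

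The manifold $M$ is simply connected. If its holonomy were a proper subgroup of $G_2$, it would have a parallel vector field \cite[\S10.2]{joyce}, and so split off a line. Each set $\{|\mathrm{Rm}|\geq c/\e\}$ would then be invariant under translations, and so would its limit in the tangent cone.

Now $|\mathrm{Rm}|\lesssim r^{-2}$ everywhere, and by Lemma \ref{geom}(2) this bound is attained, up to a constant, on the bubbles. In case (U), for small $c$, the limit set is therefore $\bigcup l_\alpha$, a union of at least three concurrent lines. In case (R), the function $r$ is proper by \eqref{b}, so the limit set is a point. Neither is translation invariant. The holonomy is $G_2$.

In case (R), normalize each metric by $\max|\mathrm{Rm}|=1$, and base it at a maximum point. As $\e\to0$, the limits are rescalings of $\R\times Y$. If a sequence with $\e\to0$ were mutually homothetic, its limit would be homothetic to its members, since their curvature maxima lie in a compact set. This contradicts the computation of the holonomy. So there are infinitely many homothety classes.

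\subsection{The Coassociative Fibration}

\emph{Case (U).} Since $r\gtrsim\e^{1/2}$, estimate \eqref{point} gives $\xi=O(\e^{5/4}r^{-2})$. Deform a fiber by the exponential of a horizontal field $v=\sum f_j\partial_{x_j}$. The form $\varphi$ is closed and vanishes on the fiber, so
\[ \exp_v^*\widetilde\varphi=-d\sum f_j\omega_j+\mathcal S(v). \]
Here $\mathcal S(v)$ is closed, and is the sum of $\exp_v^*\xi$ and terms quadratic in $(v/r,\nabla v)$.

By Lemma \ref{fiber}(3) and the contraction principle, the equation $\mathcal D(f_0,\dots,f_3)=\mathcal S(v)$ has a solution of size $O(\e^{5/4}r^{-1})$. Applying $d$ shows that $f_0$ is harmonic. It decays, so it vanishes. The deformed fiber is thus coassociative.

The solution depends smoothly on $x$. Differentiating the equation horizontally produces a source of size $O(\e^{5/4}r^{-3})$, hence $O(\e^{3/4}r^{-2})$. So $|\partial_xv|\lesssim\e^{3/4}r^{-1}\lesssim\e^{1/4}$. The map $\exp_v:M\to M$ is therefore a proper local diffeomorphism, and hence a diffeomorphism. Take $\widetilde\pi=\pi\circ\exp_v^{-1}$.

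\medskip\emph{Case (R).} We use the symmetry, as in \cite{kl}. Let $X_1,X_2,X_3$ generate $SO(3)$, and let $\mathcal E$ be the union of the non-principal orbits. It consists of one sphere over each $x\notin\K$ and one fixed point over each $x\in\K$. Thus $\mathcal E/SO(3)=Q$.

The one-form $\Theta(\widetilde\varphi)(X_1,X_2,X_3,\cdot)$ is closed and vanishes on $\mathcal E$. Write it as $dn$, with $n=0$ on $\mathcal E$. The function $n$ is a multi-moment map in the sense of \cite{ms}. The form $\widetilde\varphi$ is exact and invariant, so it vanishes on orbits. The associator identity \cite{hl} then gives
\[ |dn|=|X_1\wedge X_2\wedge X_3|. \]
So the orbit directions and $\nabla n$ span coassociative planes.

Along the spheres, this formula shows that the normal Hessian of $n$ is nondegenerate. By isotropy it is definite, and we choose the sign of $n$ to make it positive. By the unstable manifold theorem, the gradient lines leaving a given sphere form a smooth invariant four-manifold.

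Near a fixed point, linearize the action on $\R\times\C^3$, so that $\widetilde\varphi$ is standard at the origin. The quotient is $\{H\geq|z|\}$ in the coordinates $t$, $z=\sum z_j^2$ and $H=\sum|z_j|^2$. Invariant smooth functions are smooth in these coordinates. Those that vanish on $\mathcal E$ are $C^1$ multiples of $H^2-|z|^2$: divide a Taylor polynomial at the vertex, and treat the remainder by scaling.

In the flat model, $n$ is a positive multiple of $H^2-|z|^2$, with $dz(\nabla n)=0$ and $dH(\nabla n)=8n$. It follows that $n>0$ off $\mathcal E$ near the fixed point, and that $\nabla n/n$ descends to a $C^1$ field pointing into the cone. So exactly one gradient line in the quotient leaves each fixed point.

The singular values of the infinitesimal action are comparable to those in the local models. Hence $|n|\lesssim|dn|\dist(\cdot,\mathcal E)$ and $\dist(\cdot,\mathcal E)^3\lesssim|dn|$. Together these give $|n|^{3/4}\lesssim|dn|$ on $M$. Gradient lines therefore have finite length over bounded intervals of $n$, and the flow retracts $M$ continuously onto $\{n=0\}$. This set is connected and contains $\mathcal E$ as an open and closed subset, so it equals $\mathcal E$.

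Let $\widetilde\pi$ be the retraction followed by $\mathcal E\to Q$. Each fiber consists of one orbit in $\mathcal E$ and a ray of principal orbits. It is $T^*S^2$ if $x\notin\K$, and a topological cone over $\R P^3$ if $x\in\K$.

Finally, in both cases, fix $x$ with $X_{\theta(x)}$ smooth and rescale by $\e^{-1/2}$. Then $\widetilde\varphi$ converges to the product structure on $\R^3\times X_{\theta(x)}$, and our fibers converge to the product fibers. This completes the proof of Theorem \ref{main}. \qed

\section{Future Directions}\label{future}

\begin{enumerate}
\item \textbf{Other Higgs fields.} We have not treated every harmonic Higgs field of linear growth. The obstruction to closing $\hat\mu_0$ in Lemma \ref{forms} vanishes for \eqref{U} and is small for \eqref{R}. In general it appears to force a nonlinear correction to $d^*\theta=0$, which for $\Z_2$ is proportional to $\e\det(\nabla\theta)/|\theta|$.

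\item \textbf{Large $\e$.} Our estimates concern the adiabatic end of each family. It would be interesting to know what happens as $\e$ increases, and in particular whether isolated conical singularities form.

\item \textbf{A Torelli theorem.} Is a complete $G_2$-manifold with tangent cone $\R^3\times\C^2/\Gamma$ determined by a cameral cover at infinity? Lemma \ref{compare} may be a useful linear tool for this question.
\end{enumerate}

\end{document}
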